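\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{ass}{Assumption A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Fisher's golden mean exponents for the\\ random transverse-field Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ground state of the quantum Ising chain with independent random bonds and
transverse fields is studied. With $\theta=(3-\sqrt5)/2$, the mean spontaneous
magnetization at distance $\delta$ from the critical point is shown to be of
order $\delta^\theta$, and the mean critical correlation at distance $r$ to be
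of order $r^{-\theta}$. This proves two predictions made by D.~S.~Fisher in
1992, however weak the disorder. For a frozen realization, the magnetization is
bounded above and below by means of two operators in divergence form. The
exponent is then obtained from an explicit martingale.
\end{abstract}

\section{Introduction}\label{s1}

This paper deals with the critical behavior of the random transverse-field
Ising chain. The model is the quantum version of the layered Ising model of
McCoy and Wu \cite{mw}, and it is the basic example of what physicists call an
\textit{infinite disorder critical point}.

Let $(J_j)_{j\in\mathbb Z}$, $(h_j)_{j\in\mathbb Z}$ be positive numbers and
let $\sigma^x_j,\sigma^y_j,\sigma^z_j$ be the Pauli matrices at site $j$. For
the spins $p<j<q$, consider the Hamiltonians
\begin{equation}\label{eH}
\begin{aligned}
H^f_{p,q}&=-\sum_{j=p+1}^{q-2}J_j\sigma^z_j\sigma^z_{j+1}
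-\sum_{j=p+1}^{q-1}h_j\sigma^x_j,\\
H^+_{p,q}&=H^f_{p,q}-J_p\sigma^z_{p+1}-J_{q-1}\sigma^z_{q-1}.
\end{aligned}
\end{equation}
The first has free ends. In the second, the spins at $p$ and $q$ are fixed to
$+1$. Each has a unique ground state, whose expectations are written
$\langle\cdot\rangle^f_{p,q}$ and $\langle\cdot\rangle^+_{p,q}$. The couplings
will be random.

\begin{ass}
$(J_j)$ and $(h_j)$ are two independent i.i.d.\ sequences. The variables
$\ln J_0$ and $\ln h_0$ have finite sixth moments, are not both constant, and
satisfy $\E\ln J_0=\E\ln h_0$.
\end{ass}

The last equality places the chain at its critical point \cite{pf2}. We enter
the ordered phase by lowering the fields.

\begin{defi}\label{dm}
For $\delta\in[0,1]$ and $N\ge1$, the \textit{magnetization} $m_N(\delta)$ is
$\langle\sigma_0^z\rangle^+_{-N,N}$, computed with the fields
$e^{-\delta}h_j$. The \textit{spontaneous magnetization} is
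$m_\infty(\delta)=\lim_N m_N(\delta)$.
\end{defi}

\begin{defi}\label{dG}
The \textit{critical correlation} is
$G(r)=\lim_N\langle\sigma_0^z\sigma_r^z\rangle^f_{-N,N}$, computed with the
fields $h_j$.
\end{defi}

Without disorder, $m_\infty(\delta)$ and $G(r)$ are of order $\delta^{1/8}$ and
$r^{-1/4}$; see \cite{pf1}. By a nonrigorous decimation of the strongest
couplings, Fisher \cite{f1,f2} predicted that, after averaging over any amount
of disorder, both exponents become
\begin{equation}\label{etheta}
\theta=\frac{3-\sqrt5}{2}=2-\frac{1+\sqrt5}{2}=0.3819\ldots,
\qquad \theta^2-3\theta+1=0.
\end{equation}
We will prove this. Write $\asymp$ for two-sided bounds with positive constant
factors. Theorems \ref{TM} and \ref{TG} state that, under Assumption A and for
every $s>0$,
\begin{equation}\label{emain}
\E\,m_N(\delta)^s\asymp(\delta+N^{-1/2})^\theta,\qquad
\E\,m_\infty(\delta)^s\asymp\delta^\theta,\qquad
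\E\,G(r)^s\asymp r^{-\theta}.
\end{equation}
The exponent does not depend on $s$ because the averages come from rare
environments, in which the observable is of order one.

Our starting point is the method by which Russo and Trutnau \cite{rt},
following \cite{frw}, treat a one-dimensional operator whose drift is a noise
in space. They freeze the noise and pass to divergence form, so that the noise
enters only through the exponential of a primitive $\Sigma$. Estimates then
require bounds on $\Sigma$, but no regularity. Here the noise is
$\ln(J_j/h_{j+1})$ and $\Sigma$ is a random walk. No decimation is performed.
The proof has three stages:
\begin{itemize}
\item each half of the frozen chain defines an operator in divergence form,
whose resolvent at the origin is controlled by the extrema of $\Sigma$;
\item the magnetization is bounded on both sides in terms of these two
resolvents, for every choice of the couplings;
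\item averaging leads to a persistence problem for the ranges of two Brownian
motions, which is solved by a martingale.
\end{itemize}

The model has a large literature, surveyed in \cite{im}. Exact computations for
the free energy and for boundary spins go back to \cite{mw,mc,sm}, and
\cite{cgg} gives a mathematical analysis of the McCoy--Wu free energy. Rigorous
results on the disordered and ordered phases are in \cite{ckp,akn}. The
magnetization of an \textit{end} spin is an explicit functional of a random
walk \cite{ir}, and the relation between the fermionic spectrum and random walk
in a random environment is also known \cite{itr}. For a spin in the
\textit{bulk}, the available expressions are determinants of growing size
\cite{lsm,pf1,chm}. Fisher's bulk exponents have been supported numerically
\cite{yr,ir}, but we know of no earlier proof of them, for any law of the
disorder.

The number $\theta$ also governs the sign changes of the bottom of the valley
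in Sinai's model. This was found in \cite{lmf} and proved by Cheliotis
\cite{ch}, so the Brownian exponent in Section~\ref{s6} is not new. We derive
it in a different way because we need its stability under random perturbations.
Collin, Giacomin and Hu \cite{cgh} justified Fisher's picture for the
\textit{classical} Ising chain in a random longitudinal field, using a Brownian
functional closely related to our $\Phi$. The main new step of the present
paper is Theorem~\ref{Tdet}, which connects such functionals with the quantum
magnetization.

The plan is the following. Section~\ref{s2} collects correlation inequalities
and Section~\ref{s3} recalls the free fermion formulas. In Section~\ref{s4} we
study the operator in divergence form, and in Section~\ref{s5} we prove the
deterministic bounds on the magnetization. Section~\ref{s6} treats the
persistence problem. The first two estimates in (\ref{emain}) are proved in
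Section~\ref{s7} and the third in Section~\ref{s8}.

\section{Preliminaries}\label{s2}

The letters $c,C$ denote positive constants which may change from line to line.
They depend at most on the laws of $J_0,h_0$ and on the exponent $s$ in
(\ref{emain}).

Consider $H^f_{p,q}-\sum_jg_j\sigma^z_j$ with $J_j,g_j\ge0$ and $h_j>0$. We
regard vectors as functions of the configuration $\sigma=(\sigma_j)$ of
eigenvalues of the $\sigma_j^z$. By the Perron--Frobenius theorem, the ground
state is unique and can be chosen positive. A vector is \textit{even} if it is
invariant under $\sigma\mapsto-\sigma$. The ground state of $H^f_{p,q}$ is
even.

The classical Griffiths inequalities extend to this setting by Trotter's
formula; see, for instance, \cite{ckp,bg}.

\begin{prop}\label{PGr}
The ground state expectations $\langle\sigma^z_j\rangle$ and
$\langle\sigma^z_j\sigma^z_k\rangle$ are nonnegative and nondecreasing in each
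$J_i$ and $g_i$. Moreover,
$\langle\sigma^z_j\sigma^z_k\rangle\ge
\langle\sigma^z_j\rangle\langle\sigma^z_k\rangle$.
\end{prop}

\begin{rem}\label{RGr}
Letting $g_j\to\infty$ fixes the spin $j$ to $+1$. Hence the limits in
Definitions \ref{dm} and \ref{dG} exist by monotonicity. For $r\ge2$ and
$n=\lfloor r/2\rfloor$, fixing the spins at $\pm n$ and $r\pm n$ gives
\[
G(r)\le\langle\sigma^z_0\rangle^+_{-n,n}\,
\langle\sigma^z_r\rangle^+_{r-n,r+n}.
\]
The two factors depend on disjoint sets of couplings.
\end{rem}

An event is called \textit{increasing} if it is preserved when the $J_j$ are
raised and the $h_j$ are lowered. Since the couplings are independent, Harris'
inequality \cite{ha} gives
$\PP(\mathcal A\cap\mathcal B)\ge\PP(\mathcal A)\PP(\mathcal B)$ for increasing
events $\mathcal A,\mathcal B$.

\section{Previous results on free fermions}\label{s3}

Until the end of Section~\ref{s5}, the couplings are arbitrary positive
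numbers. Let $B_{p,q}$ be the square matrix with rows $p\le j<q$ and columns
$p<k\le q$ whose nonzero entries are
\begin{equation}\label{eB}
B_{j,j+1}=J_j,\qquad B_{j,j}=-h_j.
\end{equation}
It is triangular, with determinant $\prod J_j>0$. The nonzero entries of its
inverse are the numbers $e^{-W(j,k)}$, $p\le j\le k<q$, where
\begin{equation}\label{eW}
W(j,k)=\ln\frac{J_jJ_{j+1}\cdots J_k}{h_{j+1}\cdots h_k}.
\end{equation}

The next statement comes from the method of \cite{lsm,pf1}. We recall the
argument in order to fix the boundary conditions.

\begin{prop}\label{PJW}
\textup{(a)} Let $p<0<q$, $B=B_{p,q}$ and $O=B(B^TB)^{-1/2}$. Then
$\langle\sigma_0^z\rangle^+_{p,q}=\det O_{++}$, where
$O_{++}=(O_{jk})_{0\le j<q,\,0<k\le q}$.

\textup{(b)} For $q-p\ge3$, the spectral gap of $H^f_{p,q}$ restricted to even
vectors is at least $2\|B_{p+1,q-1}^{-1}\|^{-1}$.
\end{prop}

\begin{proof}
The operators $a_j=(\prod_{l<j}\sigma_l^x)\sigma^z_j$ and
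$b_j=(\prod_{l<j}\sigma_l^x)\sigma^y_j$ are anticommuting self-adjoint
involutions. They satisfy $\sigma^x_j=-ib_ja_j$ and
$\sigma_j^z\sigma_{j+1}^z=ib_ja_{j+1}$.

(a) Treat $p$ and $q$ as spins without transverse field. The Hamiltonian is
then $-i\sum B_{jk}b_ja_k$. If $B=\sum_l\lambda_le_le_l'^T$ is a singular value
decomposition, it equals
\[
-\sum_l\lambda_l\,ib(e_l)a(e'_l),\qquad
b(e)=\sum_je(j)b_j,\quad a(e')=\sum_ke'(k)a_k.
\]
The involutions $ib(e_l)a(e_l')$ commute, and $a(e_l')$ reverses only the $l$th
one. So all of them equal $1$ in a ground state. It follows that
$\langle ib_ja_k\rangle=O_{jk}$, while two distinct $a$'s, or two distinct
$b$'s, are uncorrelated. Wick's rule gives
\[
\langle\sigma_0^z\sigma_q^z\rangle
=\Big\langle\prod_{j=0}^{q-1}ib_ja_{j+1}\Big\rangle=\det O_{++},
\qquad \langle\sigma_p^z\sigma_q^z\rangle=\det O=1.
\]
By the second identity and spin flip symmetry, there is a ground state with
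$\sigma_p=\sigma_q=1$. It is the ground state of $H^+_{p,q}$.

(b) The same diagonalization applies to $H^f_{p,q}$, with the matrix (\ref{eB})
on $p<j,k<q$. Each $a(e'_l)$ exchanges even and odd vectors. Thus the even gap
is $2(\lambda_1+\lambda_2)$, where $\lambda_1\le\lambda_2$ are the two smallest
singular values. Deleting the last row and the first column leaves
$B_{p+1,q-1}$. By interlacing, $\lambda_2$ is at least the smallest singular
value of that matrix.
\end{proof}

\section{The operator in divergence form}\label{s4}

Fix $p<0<q$ and set $B_+=B_{0,q}$, $B_-=B_{p,0}$. These matrices do not involve
$h_0$. For $\eta>0$, we define $D_\pm(\eta)$ and $R(\eta)$ by
\begin{equation}\label{eR}
\begin{gathered}
\frac1{D_+(\eta)}=\big[(B_+B_+^T+\eta^2)^{-1}\big]_{00},\qquad
\frac1{D_-(\eta)}=\big[(B_-^TB_-+\eta^2)^{-1}\big]_{00},\\
R(\eta)=\frac{h_0^2\,\eta^2}{D_+(\eta)D_-(\eta)}.
\end{gathered}
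\end{equation}
The reflection $J_j\mapsto J_{-1-j}$, $h_j\mapsto h_{-j}$ of the chain
exchanges $D_+$ and $D_-$, so it suffices to study $D=D_+$. For $j\ge0$, put
\[
\Sigma_j=\sum_{i=0}^{j-1}\ln\frac{J_i}{h_{i+1}},\qquad
\mu_j=e^{2\Sigma_j},\qquad
\rho_j=J_j^{-2}e^{-2\Sigma_j}=e^{-2W(0,j)}.
\]
The partial sums of $(\rho_j)$ and of $(\mu_j)$ are the lattice counterparts of
the two changes of variable, denoted $h$ and $k$, in \cite[Section~4]{rt}.

\begin{lemma}\label{Ldiv}
We have
\begin{equation}\label{ediv}
D(\eta)=\min\bigg\{\sum_{j=0}^{q-1}
\Big(\frac{(f_{j+1}-f_j)^2}{\rho_j}+\eta^2\mu_jf_j^2\Big):
f_0=1,\ f_q=0\bigg\}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eR}), $D$ is the minimum of $|B_+^T\psi|^2+\eta^2|\psi|^2$ under the
constraint $\psi_0=1$. Set $\psi_q=0$ and $\psi_j=e^{\Sigma_j}f_j$. Then
\[
(B_+^T\psi)_{j+1}=J_j\psi_j-h_{j+1}\psi_{j+1}
=J_je^{\Sigma_j}(f_j-f_{j+1}).\qedhere
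\]
\end{proof}

\begin{rem}\label{Rdiv}
The following facts can be read from (\ref{ediv}).

(a) $D$ is nondecreasing in each $J_j$, and nonincreasing in each $h_j$ and in
$q$.

(b) $D\ge\eta^2$, and $D\ge1/Z_+$ by the Cauchy--Schwarz inequality, where
$Z_+=\sum_{j<q}\rho_j$. With $Z_-$ defined by reflection,
\[
R(\eta)\le h_0^2\min(\eta^{-2},\ \eta^2Z_+Z_-).
\]

(c) Given $\eta_0>0$, there are $M,\kappa>0$ such that
$D(\eta)\le M(\eta^2+\kappa^2)$ for all $\eta$, with equality at $\eta_0$. To
see this, use the minimizer at $\eta_0$ as a test function.
\end{rem}

The next lemma shows that $\ln D$ is determined, up to a small error, by two
extrema of $\Sigma$. The shape of the path between them plays no role.

\begin{lemma}\label{Lext}
Let $1\le n\le q$, $\ell,\Gamma\in\mathbb R$ and $\Delta\ge0$ satisfy
\[
\Big|\min_{j<n}(\Sigma_j+\ln J_j)-\ell\Big|\le\Delta,\qquad
\Big|\max_{j<n}\Sigma_j-\ell-\Gamma\Big|\le\Delta.
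\]
Then $|\frac12\ln D(e^{-\Gamma})-\ell|\le\Delta+\frac12\ln(n+1)$.
\end{lemma}

\begin{proof}
Let the minimum be attained at $j_1$ and the maximum at $j_2$. The test
function $f_j=1_{\{j\le j_1\}}$ gives $D\le(n+1)e^{2\ell+2\Delta}$.

Conversely, $\sum_{j<j_2}\rho_j\le ne^{2\Delta-2\ell}$ and
$e^{-2\Gamma}\mu_{j_2}\ge e^{2\ell-2\Delta}$. By the Cauchy--Schwarz
inequality, the sum in (\ref{ediv}) is at least
\[
e^{2\ell-2\Delta}\Big(\frac{(1-f_{j_2})^2}{n}+f_{j_2}^2\Big)
\ge\frac{e^{2\ell-2\Delta}}{n+1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{Llast}
Let $q\ge2$. Suppose that $J_{q-1}$ is lowered and that the new value of
$\rho_{q-1}$ is at most $\rho_0$. Then the new value of $D(\eta)$ is at least
half the old one.
\end{lemma}

\begin{proof}
Minimizing in (\ref{ediv}) one variable at a time, we find $D=D^{(0)}$, where
\[
D^{(j)}=\eta^2\mu_j+\frac1{\rho_j+1/D^{(j+1)}},\qquad 1/D^{(q)}=0.
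\]
For $a>0$, the map $x\mapsto(a+1/x)^{-1}$ is increasing and $1$-Lipschitz on
$]0,\infty[$. Hence $1/D^{(1)}$ increases by at most $\rho_0$, and
$\rho_0+1/D^{(1)}$ is at most doubled.
\end{proof}

\section{Magnetization in a frozen environment}\label{s5}

We keep the notation of Section~\ref{s4} and write
$m=\langle\sigma_0^z\rangle^+_{p,q}$. Let $B_+=\sum_k\lambda_ke_ke_k'^T$ be a
singular value decomposition and $\gamma_k=e_k(0)$. Let $v_\eta$ be the vector
with coordinates
\[
v_\eta(k)=\frac{\gamma_k\sqrt{\lambda_k}}{\lambda_k^2+\eta^2}.
\]
Since $1/D_+=\sum_k\gamma_k^2/(\lambda_k^2+\eta^2)$ and
$2\lambda_k\eta\le\lambda_k^2+\eta^2$, we have
\begin{equation}\label{ev}
D_+(\eta)\,|v_\eta|^2\le\frac1{2\eta}.
\end{equation}

\begin{prop}\label{Pdet}
Define the symmetric matrix
\[
Q=\frac2\pi\int_0^\infty\frac{R(\eta)}{1+R(\eta)}\,D_+(\eta)\,
v_\eta v_\eta^T\,d\eta.
\]
Then $I-Q$ is positive definite and $m=\det(I-Q)$.
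\end{prop}

\begin{proof}
For a square matrix $X$, let
$\hat X=\left(\begin{smallmatrix}0&X\\X^T&0\end{smallmatrix}\right)$. Then
\[
(\hat X-i\eta)^{-1}=
\begin{pmatrix}
i\eta(XX^T+\eta^2)^{-1}&X(X^TX+\eta^2)^{-1}\\
X^T(XX^T+\eta^2)^{-1}&i\eta(X^TX+\eta^2)^{-1}
\end{pmatrix}.
\]
The matrix $O$ of Proposition~\ref{PJW} is $2/\pi$ times the integral over
$\eta>0$ of the upper right block, for $X=B$.

The matrix $\hat B$ is the direct sum of $\hat B_+$ and $\hat B_-$, plus the
entries $-h_0$ which join row $0$ of $B_+$ to column $0$ of $B_-$. Let $u$ be
the unit vector of that row and let $S=(\hat B_+-i\eta)^{-1}$, so that
$u^TSu=i\eta/D_+$. By the Schur complement and rank one perturbation formulas,
the block of $(\hat B-i\eta)^{-1}$ corresponding to $\hat B_+$ is
\[
\Big(\hat B_+-i\eta-\frac{ih_0^2\eta}{D_-}uu^T\Big)^{-1}
=S+\frac{ih_0^2\eta}{D_-(1+R)}\,Suu^TS.
\]
We regard $e_k$ as a vector on the rows and $e_l'$ as a vector on the columns.
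Then
\[
e_k^TSe'_l=\frac{\lambda_k1_{\{k=l\}}}{\lambda_k^2+\eta^2},\qquad
e_k^TSu=\frac{i\eta\gamma_k}{\lambda_k^2+\eta^2},\qquad
u^TSe'_l=\frac{\lambda_l\gamma_l}{\lambda_l^2+\eta^2}.
\]
Integrating in $\eta$ and using $h_0^2\eta^2/D_-=RD_+$, we get
\begin{equation}\label{eO}
e_k^TO_{++}e_l'=\lambda_k^{-1/2}(I-Q)_{kl}\lambda_l^{1/2}.
\end{equation}
As $\det B_+>0$, the bases $(e_k)$ and $(e'_k)$ have the same orientation.
Therefore $m=\det O_{++}=\det(I-Q)$.

The columns $k>0$ of $B$ vanish on the rows $j<0$. Hence $B_+^TO_{++}$ is a
principal submatrix of $B^TO=(B^TB)^{1/2}$, and it is positive definite. By
(\ref{eO}), its entries in the basis $(e'_k)$ are
$\lambda_k^{1/2}(I-Q)_{kl}\lambda_l^{1/2}$. So $I-Q$ is positive definite.
\end{proof}

\begin{rem}
Minors of the square root of a Jacobi matrix were used to express layered Ising
magnetizations in \cite{chm}. The advantage of Proposition~\ref{Pdet} is that
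$h_0$ and the left half of the chain enter only through the scalar function
$R$, and monotonically.
\end{rem}

\begin{theo}\label{Tdet}
For all positive couplings,
\begin{equation}\label{edet}
\exp\Big(-\frac1\pi\int_0^\infty\ln(1+R(\eta))\,\frac{d\eta}\eta\Big)
\le m\le\inf_{\eta>0}\,(1+R(\eta))^{-1/2}.
\end{equation}
\end{theo}

\begin{proof}
\textit{Lower bound.} Letting $h_0\to\infty$ in $Q\le I$ gives
$\frac2\pi\int_0^\infty D_+v_\eta v_\eta^T\,d\eta\le I$. Return to the given
value of $h_0$, and let $\xi$ be a unit eigenvector of $I-Q$ with eigenvalue
$z$. The measure $\chi(d\eta)=\frac2\pi D_+(\xi^Tv_\eta)^2d\eta$ has mass
$|\chi|\le1$, and
\[
z=(1-|\chi|)+\int\frac{d\chi}{1+R}.
\]
Jensen's inequality yields $\ln z\ge-\int\ln(1+R)\,d\chi$. We sum over an
orthonormal basis of eigenvectors and apply (\ref{ev}).

\textit{Upper bound.} Fix $\eta_0$ and let $M_\pm,\kappa_\pm$ be given by
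Remark~\ref{Rdiv}(c) for $D_\pm$. Keep the right half of the chain, but take
$p=-1$, $J_{-1}=\kappa_-$ and the field $h_0/\sqrt{M_-}$ at the origin. In $R$,
this replaces $D_-$ by $M_-(\eta^2+\kappa_-^2)$. So $R$ does not increase, and
$R(\eta_0)$ is unchanged. By Proposition~\ref{Pdet}, $m$ does not decrease.

Now reflect the chain and repeat the operation on the other half. We are left
with a single spin, with Hamiltonian
$-(\kappa_++\kappa_-)\sigma^z-\tilde h\sigma^x$, where
$\tilde h^2=h_0^2/(M_+M_-)$. Consequently,
\[
m\le\Big(1+\frac{\tilde h^2}{(\kappa_++\kappa_-)^2}\Big)^{-1/2}.
\]
It remains to observe that
\[
R(\eta_0)=\frac{\tilde h^2\eta_0^2}
{(\eta_0^2+\kappa_+^2)(\eta_0^2+\kappa_-^2)}
\le\frac{\tilde h^2}{(\kappa_++\kappa_-)^2}.\qedhere
\]
\end{proof}

\section{A martingale for the ranges of two Brownian motions}\label{s6}

Let $w_+,w_-$ be standard Brownian motions with respect to two independent
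filtrations $(\mathcal G_t^+)$, $(\mathcal G_t^-)$ satisfying the usual
conditions. For $\Gamma>0$, set
\[
\tau_\pm(\Gamma)=\inf\Big\{t:\max_{[0,t]}w_\pm-\min_{[0,t]}w_\pm>\Gamma\Big\},
\qquad \ell_\pm(\Gamma)=\min_{[0,\tau_\pm(\Gamma)]}w_\pm.
\]
We use $\Gamma$ as time, with the filtration
$\F_\Gamma=\mathcal G^+_{\tau_+(\Gamma)}\vee\mathcal G^-_{\tau_-(\Gamma)}$, and
we study
\[
\Phi(\Gamma)=\Gamma+\ell_+(\Gamma)+\ell_-(\Gamma)\in[-\Gamma,\Gamma].
\]
At time $\tau_\pm(\Gamma)$, the motion $w_\pm$ is either at its running maximum
or at its running minimum. We put $\nu_\pm(\Gamma)=0$ in the first case and
$\nu_\pm(\Gamma)=1$ in the second, and $\nu=\nu_++\nu_-$. These processes are
right continuous. Their structure is classical; see \cite{va}.

\begin{lemma}\label{Lrange}
Let $K>0$.

\textup{(a)} On $]K,\infty[$, the jump times of $\nu_+$ and $\nu_-$ form
independent Poisson processes of intensity $d\Gamma/\Gamma$, independent of
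$\F_K$. The process $\Phi$ is continuous and piecewise linear there, with right
derivative $1-\nu$.

\textup{(b)} The variables $-\ell_\pm(K)$ are independent and uniform on
$[0,K]$.

\textup{(c)} For every interval $I$,
$\PP(\min_{[K,2K]}\Phi\in I)\le4|I|/K$.
\end{lemma}

\begin{proof}
(a) Suppose that a Brownian motion is at one end of its range, whose length is
$\Gamma$. By the gambler's ruin formula, the length reaches $\Gamma'>\Gamma$
before the other end is visited with probability $\Gamma/\Gamma'$. Applying the
strong Markov property at the successive visits to opposite ends gives the
Poisson processes. Moreover, $\ell_\pm$ has slope $-\nu_\pm$.

(b) For $0<x<K$, up to a null set, $-\ell_\pm(K)>x$ means that $w_\pm$ hits
$-x$ before $K-x$. This has probability $1-x/K$.

(c) By (b), $\Phi(K)$ has a density bounded by $1/K$. For each of the four
possible values of $(\nu_+(K),\nu_-(K))$, the difference
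$\min_{[K,2K]}\Phi-\Phi(K)$ is a function of the jump times after $K$. These
are independent of $\Phi(K)$, and a union bound concludes.
\end{proof}

For $U\ge\Gamma>0$ and $\nu\in\{0,1,2\}$, define
\[
F_\nu(\Gamma,U)=(1-\Gamma\partial_U)^\nu\,U^\theta.
\]
This amounts to applying the construction of the Az\'ema--Yor martingales
\cite{ay} once for each motion. With $z=U/\Gamma\ge1$,
\begin{equation}\label{eF}
\begin{gathered}
F_0=\Gamma^\theta z^\theta,\qquad
F_1=\Gamma^\theta z^{\theta-1}(z-\theta),\\
F_2=\Gamma^\theta z^{\theta-2}\big(z^2-2\theta z-\theta(1-\theta)\big)
=\Gamma^\theta z^{\theta-2}(z-1)(z+\theta-\theta^2).
\end{gathered}
\end{equation}
The last equality is equivalent to $\theta^2-3\theta+1=0$. Thus the golden mean
is selected by the condition $F_2(\Gamma,\Gamma)=0$. From (\ref{eF}) we obtain
\begin{gather}
0\le F_\nu\le U^\theta,\qquad |\partial_UF_\nu|\le C\Gamma^{\theta-1},
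\label{eF1}\\
F_\nu\ge\Gamma^\theta/17\quad\text{unless $\nu=2$ and $z<17/16$.}\label{eF2}
\end{gather}

\begin{prop}\label{Ppers}
Let $K_0>0$, $K_i=2^iK_0$ and $k\ge0$.

\textup{(a)} $\PP(\Phi\ge0\text{ on }[K_0,K_k])\ge c\,2^{-k\theta}$.

\textup{(b)} Let $V\ge0$ be an adapted, right continuous, nondecreasing
process. Suppose that, for some deterministic numbers $\varepsilon_i$,
\[
\E\big(V(K_{i+1})-V(K_i)\mid\F_{K_i}\big)\le\varepsilon_iK_i,\qquad 0\le i<k.
\]
Then
\[
\PP\big(\Phi+V\ge0\text{ on }[K_0,K_k]\mid\F_{K_0}\big)
\le C\,2^{-k\theta}\Big(1+\frac{V(K_0)}{K_0}\Big)^\theta
\exp\Big(C\sum_{i<k}\varepsilon_i\Big).
\]
The constants are universal.
\end{prop}

\begin{proof}
We work on the event $\{\Phi(K_0)+V(K_0)\ge0\}$, with $V=0$ for (a). Set
\[
T=\inf\{\Gamma\ge K_0:\Phi(\Gamma)+V(\Gamma)<0\},\qquad
U(\Gamma)=\Gamma+\Phi(\Gamma)+V(\Gamma).
\]
There are no downward jumps, so $U(\Gamma)\ge\Gamma$ on $[K_0,T]$. On this
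interval let $F(\Gamma)=F_{\nu(\Gamma)}(\Gamma,U(\Gamma))$.

By Lemma~\ref{Lrange}, $dU=(2-\nu)\,d\Gamma+dV$, and $\nu$ jumps up at rate
$(2-\nu)/\Gamma$ and down at rate $\nu/\Gamma$. The definition of $F_\nu$ gives
$F_{\nu+1}-F_\nu=-\Gamma\partial_UF_\nu$ and
$\partial_\Gamma F_\nu=-\nu\,\partial_UF_{\nu-1}$. Therefore
\[
\partial_\Gamma F_\nu+(2-\nu)\partial_UF_\nu
+\frac{2-\nu}\Gamma(F_{\nu+1}-F_\nu)+\frac\nu\Gamma(F_{\nu-1}-F_\nu)=0.
\]
We apply the change of variables formula. If $\nu$ and $V$ jump together, we
perform the jump of $\nu$ first. In view of (\ref{eF1}), we obtain
\begin{equation}\label{emart}
\big|F(\Gamma\wedge T)-F(K_0)-\mathcal M(\Gamma)\big|
\le C\int_{]K_0,\Gamma\wedge T]}x^{\theta-1}\,dV(x).
\end{equation}
Here $\mathcal M$ is a sum of integrals of predictable processes, bounded by
$C\Gamma^\theta$, against the two compensated Poisson processes. It is thus a
martingale starting from $0$.

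(a) If $T<\infty$, then $\Phi(T)=0$ and $\nu(T)=2$, so $F(T)=0$. By
(\ref{emart}) and (\ref{eF1}),
\[
\E\big(F(K_0);\Phi(K_0)\ge0\big)
\le(2K_k)^\theta\,\PP(\Phi\ge0\text{ on }[K_0,K_k]).
\]
The left-hand side is at least $cK_0^\theta$, by (\ref{eF2}) and because
$\PP(\Phi(K_0)\ge K_0/2)=1/8$.

(b) All expectations are now conditional on $\F_{K_0}$. Put
\[
x_i=\E F(K_i\wedge T),\qquad y_i=K_i^\theta\,\PP(T\ge K_i).
\]
By (\ref{emart}), $x_{i+1}\le x_i+C\varepsilon_iy_i$.

On $\{T\ge K_i\}$, (\ref{eF2}) leaves two possibilities. Either
$F(K_i)\ge K_i^\theta/17$, or $\nu(K_i)=2$ and $\Phi(K_i)+V(K_i)<K_i/16$. In
the second case $\Phi$ decreases at unit speed until $\nu$ jumps. So
$T\ge K_{i+1}$ requires a jump of $\nu$ in $]K_i,9K_i/8]$, or else
$V(K_{i+1})-V(K_i)>K_i/16$. Given $\F_{K_i}$, these events have probabilities
at most $1/4$ and $16\varepsilon_i$. Since $2^\theta\le2$, it follows that
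\[
y_{i+1}\le34x_i+\big(\tfrac12+32\varepsilon_i\big)y_i.
\]
Hence $u_i=\max(y_i,68x_i)$ satisfies $u_{i+1}\le(1+C\varepsilon_i)u_i$.
Finally, $u_0\le C(K_0+V(K_0))^\theta$ by (\ref{eF1}). The resulting bound on
$y_k$ is the claim.
\end{proof}

\section{About the mean magnetization}\label{s7}

Assumption A is in force from now on. We realize the environment through
Skorokhod's randomized embedding. We describe it for the right half of the
chain and omit the index $+$.

Let $P$ be the law of $(J_0,h_1)$. A \textit{mark} consists of two pairs
$(J',h')$ and $(J'',h'')$ such that
$\alpha=\ln(J'/h')\le0<\beta=\ln(J''/h'')$. Its law has density proportional to
$\beta-\alpha$ with respect to $P\otimes P$ on this set. Take i.i.d.\ marks,
indexed by $j\ge0$ and independent of $w$. Set $T_0=0$ and
\[
T_{j+1}=\inf\{t\ge T_j:w(t)-w(T_j)\in\{\alpha_j,\beta_j\}\}.
\]
Let $(J_j,h_{j+1})$ be the first or the second pair of the $j$th mark,
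according as $\alpha_j$ or $\beta_j$ is hit. The two cases have probabilities
$\beta_j/(\beta_j-\alpha_j)$ and $-\alpha_j/(\beta_j-\alpha_j)$. Since
$\ln(J_0/h_1)$ is centered, the selected pairs are i.i.d.\ with law $P$. By
construction, $\Sigma_j=w(T_j)$.

Let $\mathcal G_t$ be generated by $w$ up to time $t$ and by the marks with
$T_j\le t$. Then $w$ is a $(\mathcal G_t)$-Brownian motion. Define
\[
\zeta_j=\beta_j-\alpha_j+|\ln J_j'|+|\ln J_j''|,\qquad
n(\Gamma)=\min\{j:T_j>\tau(\Gamma)\}.
\]
The sixth moment assumption gives $\E\zeta_0^5<\infty$. The left half is
constructed in the same way, independently, and $h_0$ is independent of both
halves. All errors will be controlled by the adapted, right continuous,
nondecreasing process
\[
Y(\Gamma)=\sum_{j<n_+(\Gamma)}(1+\zeta_j^+)^5
+\sum_{j<n_-(\Gamma)}(1+\zeta_j^-)^5.
\]

We write $R_{N,\delta}$ for the function (\ref{eR}) with $q=-p=N$ and fields
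$e^{-\delta}h_j$. By Remark~\ref{Rdiv}(a), the limit $R_\infty=\lim_NR_{N,0}$
exists and $R_{N,\delta}\le R_\infty$.

\begin{lemma}\label{Lemb}
Let $\Gamma\ge1$.

\textup{(a)} $\E Y(\Gamma)\le C\Gamma^2$ and
$\E(Y(2\Gamma)-Y(\Gamma)\mid\F_\Gamma)\le C\Gamma^2$.

\textup{(b)} If $Y(\Gamma)\le N$, then
\[
\big|\tfrac12\ln R_{N,\delta}(e^{-\Gamma})-\ln h_0+\Phi(\Gamma)\big|
\le8Y(\Gamma)^{1/5}+\delta Y(\Gamma).
\]
In particular, this bound always holds for $R_\infty$, with $\delta=0$.
\end{lemma}

\begin{proof}
We treat each half separately and write $n=n(\Gamma)$.

(a) Call step $j$ the $j$th mark together with the increments of $w$ on
$[T_j,T_{j+1}]$. The steps are i.i.d., and $n$ is a stopping time for them. The
steps $j\ge n$ are therefore i.i.d.\ and independent of $\F_\Gamma$. The number
$n(2\Gamma)-n$ is at most the exit time of the walk
$(\Sigma_{n+j}-\Sigma_n)_{j\ge0}$ from $[-2\Gamma,2\Gamma]$. The walk has
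positive finite variance, so this exit time has mean at most $C\Gamma^2$.
Wald's identity gives the second estimate. The first is proved likewise,
starting from step $0$.

(b) For $j<n$ we have $\Sigma_j\in[\ell,\ell+\Gamma]$, where
$\ell=\ell(\Gamma)$. The values $\ell$ and $\ell+\Gamma$ are taken by $w$
during steps of index less than $n$. During step $j$, the motion $w$ stays
within $\zeta_j$ of both $\Sigma_j$ and $\Sigma_j+\ln J_j$. Lowering the fields
replaces $\Sigma_j$ by $\Sigma_j+\delta j$. So Lemma~\ref{Lext} applies with
$\Delta=\max_{j<n}\zeta_j+\delta n$.

We have $\max_{j<n}\zeta_j\le Y^{1/5}$,
$\frac12\ln(n+1)\le\frac52Y^{1/5}$, $n_++n_-\le Y$ and $\delta\le Y^{1/5}$. The
claim now follows from
\[
\tfrac12\ln R_{N,\delta}(e^{-\Gamma})
=\ln h_0-\delta-\Gamma-\tfrac12\ln D_+-\tfrac12\ln D_-.\qedhere
\]
\end{proof}

The next proposition provides the rare environments which carry the averages.

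\begin{prop}\label{Pgood}
There is a constant $A$ such that, for all $K\ge1$, the increasing event
\[
\mathcal A_K=\Big\{\int_{e^{-K}}^\infty R_\infty(\eta)\,\frac{d\eta}\eta
\le A\Big\}
\]
has probability at least $cK^{-\theta}$.
\end{prop}

\begin{proof}
The event is increasing by Remark~\ref{Rdiv}(a). Let $K_0\ge1$ be a constant to
be chosen and $K_i=2^iK_0$. Since $\mathcal A_K$ decreases with $K$, we may
suppose that $K=K_k$. Let $\mathcal P=\{\Phi\ge0\text{ on }[K_0,K_k]\}$ and,
for $i<k$,
\[
\mathcal B_i=\Big\{0\le\min_{[K_i,K_{i+1}]}\Phi\le2\sqrt{K_i}\Big\}
\cup\Big\{8Y(K_{i+1})^{1/5}>\sqrt{K_i}\Big\}.
\]
By Lemmas \ref{Lrange}(c) and \ref{Lemb}(a),
$\PP(\mathcal B_i)\le CK_i^{-1/2}$. Moreover, $\mathcal B_i\in\F_{K_{i+1}}$. We
apply Proposition~\ref{Ppers}(b) from time $K_{i+1}$, with $V=0$. Because
$\theta<1/2$, this gives
\[
\sum_{i<k}\PP(\mathcal P\cap\mathcal B_i)
\le C\sum_{i<k}K_i^{-1/2}2^{-(k-i)\theta}\le CK_0^{-1/2}2^{-k\theta}.
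\]
By Proposition~\ref{Ppers}(a), we can fix $K_0$ so large that
$\mathcal P\setminus\bigcup_i\mathcal B_i$ has probability at least
$c2^{-k\theta}$.

On this event, Lemma~\ref{Lemb}(b) gives
$R_\infty(e^{-\Gamma})\le h_0^2e^{-\sqrt\Gamma}$ for $K_0\le\Gamma\le K$. For
$-\infty<\Gamma\le K_0$, Remark~\ref{Rdiv}(b) gives
$R_\infty(e^{-\Gamma})\le h_0^2e^{2\Gamma}$. The integral defining
$\mathcal A_K$ is thus at most $Ch_0^2$. To finish, we intersect with the
independent event that $h_0$ does not exceed a median of its law.
\end{proof}

\begin{theo}\label{TM}
Suppose that Assumption A holds and let $s>0$. For all $\delta\in[0,1]$ and
$1\le N\le\infty$,
\[
c\,(\delta+N^{-1/2})^{(3-\sqrt5)/2}\le\E\,m_N(\delta)^s
\le C\,(\delta+N^{-1/2})^{(3-\sqrt5)/2}.
\]
\end{theo}

\begin{proof}
By dominated convergence we may take $N$ finite. Set
$L=\min(\sqrt N,1/\delta)\ge1$ and $m=m_N(\delta)$. We must show that
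$\E m^s\asymp L^{-\theta}$.

\textit{Upper bound.} Let $V_0=|\ln h_0|+8Y^{1/5}+Y/L$. We claim that
\begin{equation}\label{eup}
m\le\exp\big(\Phi(\Gamma)+V_0(\Gamma)\big),\qquad 1\le\Gamma\le L.
\end{equation}
If $Y(\Gamma)\le N$, this follows from Theorem~\ref{Tdet} and
Lemma~\ref{Lemb}(b). Otherwise $V_0(\Gamma)\ge N/L\ge L\ge-\Phi(\Gamma)$, and
(\ref{eup}) holds because $m\le1$.

For $u\ge0$, the event $\{m>e^{-u}\}$ therefore implies $\Phi+V_0+u\ge0$ on
$[1,L]$. We condition on $h_0$ and use Proposition~\ref{Ppers}(b) with $K_0=1$,
$k=\lfloor\log_2L\rfloor$ and $V=V_0+u$. The function $y^{1/5}$ is concave and
subadditive, so Lemma~\ref{Lemb}(a) allows us to take
\[
\varepsilon_i=C\big(2^{-3i/5}+2^i/L\big).
\]
The sum of these numbers over $i<k$ is bounded, and so is $\E V_0(1)$. Hence
$\PP(m>e^{-u})\le C(1+u)L^{-\theta}$, and
\[
\E m^s=\int_0^\infty se^{-su}\,\PP(m>e^{-u})\,du\le CL^{-\theta}.
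\]

\textit{Lower bound.} With the fields $e^{-\delta}h_j$, we have
$Z_+=\sum_{j<N}e^{-2W(0,j)-2\delta j}$, where $W$ refers to the original
fields. The sequence $W(0,j)-\ln J_0$ is a centered random walk with finite
variance. Apply Kolmogorov's inequality on the ranges $j\le2^iL^2$, $i\ge0$.
For a large constant $C_1$, it shows that with probability at least $9/10$,
\[
W(0,j)\ge-C_1L-\frac{j}{2L}\qquad\text{for all }j\ge0.
\]
In both cases $L=\sqrt N$ and $L=1/\delta$, this implies $Z_+\le e^{CL}$. The
same holds for $Z_-$. So, with $K=C_2L$ and $C_2$ large, the increasing event
$\{h_0^2Z_+Z_-\le e^{2K}\}$ has probability at least $1/2$.

By Harris' inequality and Proposition~\ref{Pgood}, its intersection with
$\mathcal A_K$ has probability at least $cL^{-\theta}$. On this intersection,
Remark~\ref{Rdiv}(b) gives
\begin{equation}\label{eint}
\int_0^\infty R_{N,\delta}(\eta)\,\frac{d\eta}\eta
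\le A+e^{2K}\int_0^{e^{-K}}\eta\,d\eta\le A+1.
\end{equation}
Theorem~\ref{Tdet} then yields $m\ge e^{-(A+1)/\pi}$.
\end{proof}

\section{Relation with the critical correlation}\label{s8}

In this section $\delta=0$. The lower bound on $G(r)$ must be obtained with
free ends, whereas Theorem~\ref{Tdet} concerns fixed boundary spins. We will
attach the boundary spins by very weak bonds. The next lemma shows that this
hardly changes the correlation.

\begin{lemma}\label{Lweak}
Let $p<0<r<q$ and suppose that $J_p,J_{q-1}\le\varepsilon$. Then
\[
\big|\langle\sigma^z_0\sigma^z_r\rangle^+_{p,q}
-\langle\sigma^z_0\sigma^z_r\rangle^f_{p,q}\big|
\le2\big(\varepsilon\,\|B_{p+1,q-1}^{-1}\|\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Omega$ and $\Omega_+$ be the positive normalized ground states of
$H^f=H^f_{p,q}$ and $H^+=H^+_{p,q}$, and let $E_0$ be the lowest eigenvalue of
$H^f$. Since $\Omega$ is even, $(\Omega,H^+\Omega)=E_0$. Consequently,
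$(\Omega_+,H^f\Omega_+)\le E_0+2\varepsilon$. Consider the even unit vector
\[
\Psi(\sigma)=\Big(\frac{\Omega_+(\sigma)^2+\Omega_+(-\sigma)^2}2\Big)^{1/2}.
\]
Each $\sigma_j^z\sigma_k^z$ has the same expectation in $\Psi$ as in
$\Omega_+$. By the Cauchy--Schwarz inequality, each $\sigma_j^x$ has at least
as large an expectation in $\Psi$ as in $\Omega_+$. Hence
$(\Psi,H^f\Psi)\le E_0+2\varepsilon$, and Proposition~\ref{PJW}(b) gives
\[
1-(\Psi,\Omega)^2\le\varepsilon\,\|B_{p+1,q-1}^{-1}\|.
\]
The expectations of an operator of norm one in $\Psi$ and in $\Omega$ differ by
at most $2(1-(\Psi,\Omega)^2)^{1/2}$.
\end{proof}

We can now prove the second of Fisher's predictions.

\begin{theo}\label{TG}
Suppose that Assumption A holds and let $s>0$. For all sufficiently large $r$,
\[
c\,r^{-(3-\sqrt5)/2}\le\E\,G(r)^s\le C\,r^{-(3-\sqrt5)/2}.
\]
\end{theo}

\begin{proof}
By Remark~\ref{RGr}, $\E G(r)^s\le(\E m_{\lfloor r/2\rfloor}(0)^s)^2$. So the
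upper bound follows from Theorem~\ref{TM}.

For the lower bound, take $p=-r$, $q=2r$, $\varepsilon=e^{-2\sqrt r}$ and
$K=4\sqrt r$. The \textit{weakened chain} is obtained by replacing $J_p$ and
$J_{q-1}$ by $J_p\wedge\varepsilon$ and $J_{q-1}\wedge\varepsilon$. This does
not affect $H^f_{p,q}$. Let $\mathcal D$ be the increasing event on which:
\begin{itemize}
\item[(i)] $W(j,k)\ge-\sqrt r$ for $p\le j\le k<q$, and
$h_0,h_r\le e^{\sqrt r}$;
\item[(ii)] for $x=0$ and for $x=r$,
\[
\frac{J_{x+1}\cdots J_{q-2}\,(J_{q-1}\wedge\varepsilon)}
{h_{x+1}\cdots h_{q-1}}\ge1,\qquad
\frac{(J_p\wedge\varepsilon)\,J_{p+1}\cdots J_{x-2}}
{h_{p+1}\cdots h_{x-1}}\ge1.
\]
\end{itemize}

We first check that $\PP(\mathcal D)\ge c$ for large $r$. By Donsker's theorem,
with probability bounded below,
\[
\Big|\sum_{i=p}^{j-1}\ln\frac{J_i}{h_i}-\frac{4(j-p)}{\sqrt r}\Big|
\le\frac{\sqrt r}4\qquad\text{for }p\le j\le q.
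\]
With probability tending to one, $|\ln J_i|$ and $|\ln h_i|$ are at most
$\sqrt r/4$ for all $p\le i\le q$. Together, these bounds imply (i). They also
show that the logarithms of the ratios in (ii) are at least
$4(r-1)/\sqrt r-3\sqrt r$, which is positive for large $r$.

Let $\mathcal A_K'$ be the translate of $\mathcal A_K$ to the site $r$. By
Harris' inequality and Proposition~\ref{Pgood},
\[
\PP(\mathcal D\cap\mathcal A_K\cap\mathcal A_K')\ge cK^{-2\theta}
\ge cr^{-\theta}.
\]
It remains to show that $G(r)\ge c$ on this event.

Take $x\in\{0,r\}$ as the origin, and let $R$ and $Z_\pm$ refer to the chain
between $p$ and $q$. By (i), $Z_\pm\le2re^{2\sqrt r}$, so
$h_x^2Z_+Z_-\le e^{2K}$ for large $r$. As in (\ref{eint}), we get
$\int_0^\infty R\,d\eta/\eta\le A+1$. Condition (ii) is the hypothesis of
Lemma~\ref{Llast} on each side of $x$. Hence weakening the chain multiplies $R$
by at most $4$. By Theorem~\ref{Tdet}, the magnetizations of the weakened chain
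at $0$ and at $r$ are both at least $e^{-4(A+1)/\pi}$.

Finally, (i) and (\ref{eW}) give $\|B_{p+1,q-1}^{-1}\|\le3re^{\sqrt r}$.
Proposition~\ref{PGr} and Lemma~\ref{Lweak}, applied to the weakened chain,
yield
\[
G(r)\ge\langle\sigma_0^z\sigma_r^z\rangle^f_{p,q}
\ge e^{-8(A+1)/\pi}-2\big(3re^{-\sqrt r}\big)^{1/2}.
\]
For large $r$, the right-hand side is bounded below by a positive constant.
\end{proof}

\begin{rem}
Theorems \ref{TM} and \ref{TG} determine the exponents and exclude logarithmic
corrections. They do not assert that $\delta^{-\theta}\E m_\infty(\delta)$ or
$r^\theta\E G(r)$ converges.
\end{rem}

\end{document}
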